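\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\setenumerate{label=(\roman*)}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\wt}{\widetilde}
\newcommand{\tphi}{\widetilde{\phi}}
\newcommand{\CO}{\mathcal{CO}}
\newcommand{\calS}{\mathcal{S}}
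\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\QH}{QH}
\DeclareMathOperator{\CF}{CF}
\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\PU}{PU}

\title[Continuity of the spectral norm on toric and flag manifolds]{$C^0$-continuity of the spectral norm \\ on monotone toric and flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a closed monotone toric manifold of any dimension, a monotone manifold of complete flags, or a product of these. We show that the spectral norm on $\Ham(X)$, over any field, is locally Lipschitz with respect to the $C^0$-distance. This answers a question of Oh for these manifolds. The proof uses Floer theory over the group ring of $\rH_2(X;\ZZ)$. With these coefficients the quantum cohomology of a toric manifold is a Jacobian ring with very few units, each of which comes from a loop in the torus. This allows us to correct an arbitrary Hamiltonian path ending at a $C^0$-small map to one that is spectrally small.
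\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}

Let $(X,\omega)$ be a closed symplectic manifold with a Riemannian distance $d$, and let $\kk$ be a field. The group $\Ham(X)$ carries the $C^0$-distance $d(\phi,\psi)=\max_x d(\phi(x),\psi(x))$. It also carries the \emph{spectral norm}
\[
\gamma(\phi)=\inf_{\tphi}\,\big(c(1,\tphi)+c(1,\tphi^{-1})\big),
\]
where $\tphi$ runs over the lifts of $\phi$ to the universal cover $\wt{\Ham}(X)$, and $c(1,\cdot)$ is the spectral invariant over $\kk$ of the unit in quantum homology. The aim of this paper is to show that the former controls the latter on a large family of Fano manifolds.

Oh \cite[Question 5.13]{OhQ} asked whether $\gamma$ is always $C^0$-continuous. This holds for $\RR^{2n}$ by Viterbo \cite{Vit}, for closed surfaces by Seyfaddini \cite{Sey}, for aspherical manifolds by Buhovsky--Humili\`ere--Seyfaddini \cite{BHS}, for negatively monotone manifolds by Kawamoto \cite{Kaw1}, and for $\CP^n$ by Shelukhin \cite{She} (see also \cite{Kaw1}). For other positively monotone manifolds Kawamoto has two partial results. If $\phi$ is $C^0$-small then $c(1,\tphi)+c(1,\tphi^{-1})$ is close to an integer multiple of the minimal area of a sphere \cite[Theorem 1]{Kaw1}. And the asymptotic version of $\gamma$ is continuous when quantum homology is semisimple \cite[Theorem F]{Kaw2}. To our knowledge, $\CP^n$ is the only positively monotone manifold for which Oh's question has been answered in the literature.

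The difficulty lies in the choice of lift. A $C^0$-small Hamiltonian diffeomorphism is not known to be the end of a $C^0$-small Hamiltonian path, and changing the path by a loop can change the above sum by a definite amount. One therefore has to \emph{find} a good path.

\begin{definition}
A symplectic manifold $X$ is \emph{admissible} if it is a finite product of closed toric manifolds and manifolds $\Fl_r$ of complete flags in $\CC^r$ (with $\mathrm{U}(r)$-invariant forms), and $[\omega]=c_1(X)$. The tori and the groups $\PU(r)$ act on the factors. A \emph{standard loop} is a loop in the product of these groups, viewed as an element of $\pi_1\Ham(X)$.
\end{definition}

Up to rescaling $\omega$, this includes every monotone toric manifold. Our main result is the following.

\begin{mainthm}[Section \ref{sscNorm}]
\label{thmA}
Let $X$ be admissible. There exist $C,\delta_0>0$, independent of $\kk$, such that if $0<\delta\le\delta_0$ and $\phi\in\Ham(X)$ satisfies $d(\phi,\id)\le\delta$, then
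\[
\gamma(\phi)\le C\delta .
\]
More precisely, for every lift $\tphi$ there is a standard loop $\ell$ with $c(1,\ell\tphi)+c(1,(\ell\tphi)^{-1})\le C\delta$.
\end{mainthm}

\begin{maincor}[Section \ref{sscNorm}]
\label{corB}
On an admissible manifold $\gamma$ is $C^0$-continuous. It extends to a continuous, conjugation-invariant norm on the $C^0$-closure $\overline{\Ham}(X)$ of $\Ham(X)$ in the homeomorphism group.
\end{maincor}

For example, these results apply to $(S^2)^n$ and to all monotone products of projective spaces. They also apply to toric Fano manifolds whose quantum homology is not semisimple, such as that of Ostrover--Tyomkin \cite{OT}.

Our choice of coefficients has a parallel in Smith's work on monotone tori \cite{Smith}. Rather than twisting Floer theory by one local system at a time, he weights holomorphic discs by monomials in a group ring. The closed--open map then takes values in the Jacobian ring of the superpotential, and questions about quantum cohomology become questions in commutative algebra. Smith uses the group ring of $\rH_1(L)$, and notes that one may also twist by a character of $\rH_2(X)$. We keep all of these characters at once, and so work with
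\[
\QH_*(X)=\rH_*(X;\ZZ)\otimes\ZZ[\rH_2(X;\ZZ)],
\]
writing $q^A$ for the monomial associated to $A\in\rH_2(X;\ZZ)$. Each Hamiltonian loop $\ell$ has a Seidel element $\calS(\ell)$, which is a unit in this ring, defined up to factors $\pm q^A$. With these coefficients there are no other units.

\begin{mainthm}[Section \ref{sscProducts}]
\label{thmC}
If $X$ is admissible then every unit in $\QH_*(X)$ is of the form $\pm q^A\calS(\ell)$ for a standard loop $\ell$.
\end{mainthm}

\begin{example}
For $X=\CP^n$, with hyperplane class $H$, the relation $H^{n+1}=q$ gives $\QH_*(X)=\ZZ[H^{\pm1}]$. The units are $\pm H^k$, and $H$ is the Seidel element of a circle action.
\end{example}

Theorem \ref{thmC} follows quite quickly from known presentations of the rings involved. What matters is the choice of coefficients: over the usual Novikov ring the statement is false, even integrally (Section \ref{sscEx1}). To deduce Theorem \ref{thmA}, we show that a path ending at a $C^0$-small map determines a unit \emph{over the group ring}, which measures the failure of the path to be spectrally small. Theorem \ref{thmC} then supplies a loop that cancels this unit.

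\begin{remark}
The construction of the unit builds on several earlier ideas. Passing from $\phi$ to $\phi\times\phi^{-1}$, and using the swap of the two factors to fix an open set, is due to Buhovsky--Humili\`ere--Seyfaddini \cite{BHS}; we apply the swap along the whole diagonal in order to get a linear bound. Removing fixed points with a small Morse function goes back to Seyfaddini \cite{Sey}. Spectral norms twisted by units appear in Kislev--Shelukhin \cite{KS}, and zero-energy pairs of pants were exploited by \c{C}ineli--Ginzburg--G\"urel \cite{CGG}.
\end{remark}

\begin{remark}
We do not settle Oh's question for arbitrary closed manifolds, nor for non-monotone toric manifolds. Section \ref{sscEx2} shows where the method stops for Grassmannians.
\end{remark}

\subsection{Mirror symmetry picture}

For each character $B:\rH_2(X;\ZZ)\to\CC^\times$ one expects a mirror superpotential $W_B$, whose critical locus is the spectrum of the $B$-twisted quantum cohomology. For fixed $B$ this locus is finite. Its ring of functions has many units, because the values at different critical points are unrelated.

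The space $\Spec(\QH_*(X)\otimes\CC)$ is the union of these critical loci over all $B$. For admissible $X$ it is irreducible, so varying $B$ links the critical points together. In fact it is the complement of a hypersurface in affine space. A unit is then determined, up to a scalar, by its orders of vanishing along the components of this hypersurface. In the toric case the components are hyperplanes, each cut out by the class of a toric divisor, and each such class is the Seidel element of a circle action.

\subsection{Structure of the paper}

In Section \ref{secUnits} we recall Hamiltonian Floer theory over the group ring and construct the unit associated to a $C^0$-small map. Section \ref{secMain} computes the units, first for toric manifolds and then for flag manifolds, and deduces the main results. Section \ref{secExamples} gives two examples.

\section{Units from $C^0$-small maps}
\label{secUnits}

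\subsection{Floer theory over the group ring}
\label{sscFloer}

Call a Morse function \emph{even} if all of its indices are even. A closed connected manifold with such a function is simply connected, its homology is torsion-free and lies in even degrees, and the function has a single local maximum. Admissible manifolds have even Morse functions, namely generic components of the moment map of a maximal torus.

Let $M$ be a closed connected symplectic $2m$-manifold with $[\omega]=c_1(M)$ which has an even Morse function. The ring $\QH_*(M)$ is commutative, with unit $1=[M]$, and $q^A$ has degree $-2c_1(A)$. We recall some standard facts from \cite{MS,OhSpec,Sei}. Monotonicity ensures that classical transversality applies and that no completions are needed.

A non-degenerate Hamiltonian $H$ has a Floer complex $\CF_*(H)$ over $\ZZ$. It is generated by capped $1$-periodic orbits $(z,w)$, where two cappings are identified if their difference is null-homologous. The action is $\int H(t,z(t))\,dt-\int w^*\omega$. The monomial $q^A$ acts by recapping, lowering action by $c_1(A)$ and degree by $2c_1(A)$. Degrees are normalised to agree with Morse indices for $C^2$-small Morse functions.

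The PSS map is a $\ZZ[\rH_2(M)]$-linear isomorphism from $\QH_*(M)$ to the homology of this complex, and it takes the quantum product to the pair-of-pants product. If two Hamiltonians have the same mean and generate the same element of $\wt{\Ham}(M)$, then their filtered Floer homologies agree compatibly with PSS. If $H$ is autonomous then, for every $\eps>0$, the class $1$ is represented by a cycle of action at most $\max H+\eps$.

To define spectral invariants we change coefficients to $\kk[t^{\pm1}]$ by $q^A\mapsto t^{c_1(A)}$. For a non-zero homogeneous class $a$, the number $c(a,H)$ is the least action of a cycle representing $a$. It extends continuously to degenerate $H$, and we write it as $c(a,\tphi)$ if $H$ has mean zero and generates $\tphi$. We have $c(1,0)=0$ and $c(1,H)\le\int\max H_t\,dt$, and the triangle inequality $c(ab,\tphi\wt\psi)\le c(a,\tphi)+c(b,\wt\psi)$.

For a homogeneous unit $u\in\QH_*(M)$ define
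\[
\gamma_u(\tphi)=c(u,\tphi)+c(u^{-1},\tphi^{-1}).
\]
This is unchanged if $u$ is multiplied by $\pm q^A$, and $\gamma(\phi)=\inf_{\tphi}\gamma_1(\tphi)$. We write $\|\tphi\|$ for the infimum of $\int\osc H_t\,dt$ over all $H$ generating $\tphi$, where $\osc=\max-\min$. This Hofer seminorm is conjugation-invariant.

Finally, a Hamiltonian loop $\ell$ acts on capped orbits, once we choose how it acts on one capping. On homology the resulting isomorphism is multiplication by a homogeneous unit, the Seidel element \cite{Sei}. Modulo factors $\pm q^A$, the map $\calS$ is a homomorphism and satisfies $\calS(\ell_1\times\ell_2)=\calS(\ell_1)\otimes\calS(\ell_2)$. We use the convention in which
\begin{equation}
\label{eqSeidel}
c(a,\ell\tphi)=c(\calS(\ell)a,\tphi)+\text{constant},
\end{equation}
where the constants for $\ell$ and $\ell^{-1}$ are opposite. The other convention inverts $\calS$, which would not affect anything below.

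\begin{lemma}
\label{lemProps}
For homogeneous units $u$, $u_1$, $u_2$ the following hold:
\begin{enumerate}
\item\label{itmPos} $\gamma_u\ge0$.
\item\label{itmHofer} $\gamma_u(\tphi)\le\gamma_u(\wt\psi)+\|\tphi\wt\psi^{-1}\|$.
\item\label{itmSeidel} $\gamma_{\calS(\ell)}(\tphi)=\gamma_1(\ell\tphi)$.
\item\label{itmKunneth} On a product, $\gamma_{u_1\otimes u_2}(\tphi_1\times\tphi_2)=\gamma_{u_1}(\tphi_1)+\gamma_{u_2}(\tphi_2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first two follow from the triangle inequality and the bound on $c(1,H)$. The third follows from \eqref{eqSeidel}, since loops are central in $\wt{\Ham}(M)$. The fourth follows from the product formula
\[
c(a_1\otimes a_2,\tphi_1\times\tphi_2)=c(a_1,\tphi_1)+c(a_2,\tphi_2)
\]
of Entov--Polterovich \cite[Theorem 5.1]{EP}. This is a statement about tensor products of filtered complexes, and holds over any field.
\end{proof}

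\subsection{Maps that fix an open set}

Fix a Riemannian metric on $M$. For a function $E$ on $M$, write $X_E$ for its Hamiltonian vector field, $\phi_E^s$ for its flow, and $\phi_E=\phi_E^1$. By Gronwall's inequality in normal coordinates there is an $\eta>0$ such that $\|X_E\|_{C^1}\le\eta$ implies
\begin{equation}
\label{eqMove}
d(x,\phi_E^s(x))\ge\tfrac s2\,|X_E(x)|\qquad\text{for all $x\in M$ and $0\le s\le2$.}
\end{equation}
If $E$ is Morse then, for $\eta$ small enough, its critical points are non-degenerate orbits of $E$ and of $2E$, with degree equal to their Morse index.

\begin{proposition}
\label{propUnit}
Let $E$ be an even Morse function with $\osc E<\frac12$ and $\|X_E\|_{C^1}\le\eta$. Let $\wt\Theta\in\wt{\Ham}(M)$ be a lift of a map $\Theta$ which is the identity on a connected open set $U\supset\Crit E$. Suppose that
\begin{equation}
\label{eqNoFix}
\phi_E(x)\ne\Theta^{\pm1}(x)\qquad\text{for all $x\notin\Crit E$.}
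\end{equation}
Then there is a homogeneous unit $u\in\QH_*(M)$ such that $\gamma_u(\wt\Theta)\le2\osc E$ over every field.
\end{proposition}

\begin{proof}
Let $K$ be a Hamiltonian of mean zero generating $\wt\Theta$, with flow $\Theta^t$. Then $\overline K_t=-K_{1-t}$ generates $\wt\Theta^{-1}$. Let $H_1$ be the concatenation `$E$, then $K$' and let $H_2$ be `$\overline K$, then $E$'. We parametrise each by a unit time interval, so that it vanishes near the endpoints. Let $H_3$ be `$H_1$, then $H_2$', on the time interval $[0,2]$. The three time-one maps are $\Theta\phi_E$, $\phi_E\Theta^{-1}$ and $\phi_E^2$, and $H_3$ generates the same element of $\wt{\Ham}(M)$ as $2E$.

\emph{The generators.} By \eqref{eqNoFix} and \eqref{eqMove}, each of the three maps has fixed-point set $\Crit E$. These fixed points are non-degenerate, because $\Theta$ is the identity near them.

Let $p_0$ be the maximum of $E$. For $p\in U$ the path $\Theta^t(p)$ is a loop. Cap it for $p=p_0$, and transport this capping to each critical point along a path in $U$. Along such a path we have a family of critical points of the action functional of $K$, so the action is a constant, $\alpha$. The linearised flows form a continuous family of loops of symplectic matrices, so their Maslov index is also a constant, $\nu$.

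Use these cappings for $H_1$, the reversed cappings for $H_2$, and the glued cappings for $H_3$. With the appropriate sign convention for $\nu$, the generators $x_i(p)\in\CF_*(H_i)$ associated to $p\in\Crit E$ then have the following actions and degrees:
\[
\begin{array}{c|ccc}
 & x_1(p) & x_2(p) & x_3(p)\\ \hline
\text{action} & E(p)+\alpha & E(p)-\alpha & 2E(p)\\
\text{degree} & \ind p+2\nu & \ind p-2\nu & \ind p
\end{array}
\]
All degrees are even, so all three differentials vanish. Write $x_i=x_i(p_0)$, and let $u,v,w\in\QH_*(M)$ be the classes represented by $x_1,x_2,x_3$ respectively.

Consider a generator $q^Ax_3(p)$ of degree $2m$. Since $\ind p\le2m$ we have $c_1(A)\le0$. If $c_1(A)<0$ then its action is at least $2\min E+1$, which exceeds $2\max E$. If $c_1(A)=0$ then $p=p_0$ and its action is exactly $2\max E$. Hence, for small $\eps>0$:
\begin{itemize}
\item[$(*)$] the generators of $\CF_{2m}(H_3)$ with action at most $2\max E+\eps$ are the $q^Ax_3$ with $c_1(A)=0$.
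\end{itemize}
Applying this to a cycle representing $1$, we get $1=\lambda w$, where $\lambda$ is an integer combination of monomials $q^A$ with $c_1(A)=0$.

\emph{The product.} We claim that $uv=\pm w$. We use the model of the pair of pants from \cite{AS}. Take the strips $\RR\times[0,1]$ and $\RR\times[1,2]$, with coordinates $(s,t)$. For $s\le0$ glue each strip to itself to form a cylinder, and for $s\ge0$ glue them to each other to form a single cylinder. Floer's equation
\[
\partial_sf+J(\partial_tf-X_{H_3})=0
\]
makes sense on this surface, for a domain-dependent compatible $J$, because $H_3$ vanishes near the seams. The energy $\int|\partial_sf|^2$ of a solution is the sum of the actions of its inputs minus the action of its output.

Take the inputs to be $x_1$ and $x_2$, so that the sum of their actions is $2\max E$. By $(*)$, a solution whose output has degree $2m$ has energy zero, and so is independent of $s$. There is exactly one such solution, namely the orbit of $H_3$ through $p_0$, and its output is $x_3$.

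This solution has index zero. An element $\xi$ of the kernel of its linearised operator solves Floer's equation for a quadratic Hamiltonian, and decays at the ends. The same energy identity shows that $\xi$ is independent of $s$, and so $\xi=0$. The solution is therefore regular (compare \cite{CGG}).

To make the remaining moduli spaces regular we may need a small Hamiltonian perturbation. This does not change our count. Indeed, as the perturbation tends to zero, so does the energy of any solution with inputs $x_1,x_2$ and output of degree $2m$. No bubbling or breaking can then occur, and these solutions converge to the regular one above. So the product of $x_1$ and $x_2$ is $\pm x_3$, which proves the claim.

\emph{The estimate.} It follows that $u$ is a unit, with inverse $\pm\lambda v$. This inverse is represented by $\pm\lambda x_2$, which has the same action as $x_2$. The triangle inequality and the bound $c(1,-E)\le-\min E$ give
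\[
c(u,K)\le c(u,H_1)-\min E\le\osc E+\alpha,\qquad c(u^{-1},\overline K)\le c(u^{-1},H_2)-\min E\le\osc E-\alpha .
\]
Adding these proves the result.
\end{proof}

\subsection{The swap near the diagonal}

For the rest of this section, let $X$ be a closed connected symplectic manifold with $[\omega]=c_1(X)$ which has an even Morse function. Let $M=X\times X$, with the form $\omega\oplus\omega$ and the product metric. Write $\sigma(x,y)=(y,x)$, and let $N_r$ be the open $r$-neighbourhood of the diagonal $\Delta$. This is connected and $\sigma$-invariant.

\begin{lemma}
\label{lemSwap}
There is a constant $C_1$ such that for all small $r>0$ there exists $\wt g\in\wt{\Ham}(M)$ with the following properties: $\|\wt g\|\le C_1r^2$, its endpoint $g$ is $C_1$-Lipschitz, and $g=\sigma$ on $N_r$.
\end{lemma}

\begin{proof}
The diagonal is a symplectic submanifold. It is fixed by the symplectic involution $\sigma$, which acts as $-1$ on its normal bundle. By the equivariant symplectic neighbourhood theorem, we may identify a neighbourhood of $\Delta$ with a disc bundle in a Hermitian vector bundle, in such a way that $\sigma$ is $v\mapsto-v$ and the function $h=|v|^2/2$ generates fibrewise rotation at unit speed. There is a constant $\kappa$ with $N_r\subset\{h\le\kappa r^2\}$ for all small $r$.

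Fix a smooth function $\chi$ with $\chi(s)=s$ on $[0,1]$ and $\chi(s)=0$ for $s\ge2$. Let $\wt g$ be generated by $\pi\kappa r^2\chi(h/\kappa r^2)$, which has oscillation $O(r^2)$. The map $g$ rotates $v$ through the angle $\pi\chi'(h/\kappa r^2)$, so it equals $\sigma$ on $N_r$. The derivative of this angle is $O(1/r)$ and is supported where $|v|=O(r)$. Hence $Dg$ is bounded independently of $r$.
\end{proof}

\subsection{Morse functions with steep critical points}

To apply Proposition \ref{propUnit} we need Morse functions whose gradients stay large up to a short distance from $\Delta$.

\begin{lemma}
\label{lemMorse}
There are constants $b,C_2>0$ such that for all small $r>0$ there is an even Morse function $F_r$ on $M$, with critical points on $\Delta$, satisfying
\[
\osc F_r\le C_2,\qquad\|X_{F_r}\|_{C^1}\le C_2/r,\qquad|X_{F_r}|\ge b\ \text{ outside }N_{r/2}.
\]
\end{lemma}

\begin{proof}
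Start with an even Morse function $F$ on $M$, and move its critical points onto $\Delta$ by a diffeomorphism. After multiplying $F$ by a constant, the critical points $p$ have disjoint Morse charts $\{|z|<3\}$ in which $F=F(p)+Q(z)$, with $Q=\sum\pm z_i^2$. Choose $\kappa'>0$ so that, for all small $r$, the balls $\{|z|\le\eps\}$ with $\eps=\kappa'r$ lie in $N_{r/2}$.

Fix a smooth non-increasing function $\beta$ with $\beta=1$ on $[0,1]$ and $\beta=0$ on $[2,3]$. Let $F_r=F$ outside the charts, and in each chart put
\[
F_r=F(p)+Q(z)\bigg(\frac{\beta(|z|)}{\sqrt{\eps^2+|z|^2}}+1-\beta(|z|)\bigg).
\]
For $|z|\le1$ this is $F(p)+\eps G(z/\eps)$, where $G(y)=Q(y)/\sqrt{1+|y|^2}$ has bounded first and second derivatives. For $|z|\ge1$ it is bounded in $C^2$ independently of $r$. This gives the two upper bounds. The Hessian at $p$ is that of $Q/\eps$, so the index is unchanged.

In polar coordinates $z=s\theta$ we have $F_r=F(p)+Q(\theta)\rho(s)$, where
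\[
\rho=\beta\rho_0+(1-\beta)s^2,\qquad\rho_0=s^2/\sqrt{\eps^2+s^2}.
\]
Now $\rho_0'\ge\rho_0/s$. Also $\beta'\cdot(\rho_0-s^2)\ge0$, because $\beta'\le0$ and $\beta'$ is supported where $s\ge1$. So $\rho'\ge\rho/s$. On the unit sphere we have $4Q^2+|\nabla_\theta Q|^2=4$, and hence in the Euclidean metric
\[
|dF_r|^2=Q(\theta)^2(\rho')^2+|\nabla_\theta Q|^2(\rho/s)^2\ge(\rho/s)^2 .
\]
The function $\rho/s$ is positive for $s>0$, so there are no new critical points. It is at least $1/\sqrt2$ for $s\ge\eps$. Together with the fixed lower bound for $|dF|$ outside the charts, this gives the constant $b$.
\end{proof}

\subsection{The unit of a $C^0$-small map}

\begin{proposition}
\label{propEstimate}
There exist $C,\delta_0>0$ with the following property. If $0<\delta\le\delta_0$ and $\tphi\in\wt{\Ham}(X)$ lifts a map $\phi$ with $d(\phi,\id)\le\delta$, then there is a homogeneous unit $u\in\QH_*(X\times X)$ such that
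\[
\gamma_u(\tphi\times\tphi^{-1})\le C\delta
\]
over every field.
\end{proposition}

\begin{proof}
Put $r=\sqrt\delta$, take $\wt g$ from Lemma \ref{lemSwap}, and define
\[
\wt\Theta=\wt g\,(\tphi\times\id)\,\wt g^{-1}\,(\id\times\tphi^{-1}).
\]
Then $\wt\Theta\,(\tphi\times\tphi^{-1})^{-1}$ is the commutator of $\wt g$ and $\tphi\times\id$, so
\begin{equation}
\label{eqHofer}
\|\wt\Theta\,(\tphi\times\tphi^{-1})^{-1}\|\le2\|\wt g\|\le2C_1\delta .
\end{equation}
Since $g$ is $C_1$-Lipschitz, the endpoint $\Theta$ and its inverse move each point by at most $(C_1+1)\delta$.

Take $\delta_0$ small enough that $\delta<r/2$. On $N_r$ we have $g=g^{-1}=\sigma$, so for $(x,y)\in N_{r/2}$ the four factors of $\Theta$ act as
\[
(x,y)\mapsto(x,\phi^{-1}y)\mapsto(\phi^{-1}y,x)\mapsto(y,x)\mapsto(x,y).
\]
Thus $\Theta$ is the identity on $U=N_{r/2}$.

Fix a constant $C_3>2(C_1+1)/b$ and let $E=C_3\delta F_r$, with $F_r$ as in Lemma \ref{lemMorse}. Then $\osc E\le C_2C_3\delta$ and $\|X_E\|_{C^1}\le C_2C_3\sqrt\delta$. For $\delta_0$ small these are less than $\frac12$ and $\eta$ respectively.

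We check \eqref{eqNoFix}. If $x\in U$ then $\Theta^{\pm1}(x)=x$, and by \eqref{eqMove} $\phi_E$ fixes $x$ only if $x$ is critical. If $x\notin U$ then \eqref{eqMove} gives
\[
d(x,\phi_E(x))\ge\tfrac12C_3b\delta>(C_1+1)\delta\ge d(x,\Theta^{\pm1}(x)).
\]
So Proposition \ref{propUnit} provides a homogeneous unit $u$ with $\gamma_u(\wt\Theta)\le2C_2C_3\delta$. By \eqref{eqHofer} and Lemma \ref{lemProps}\ref{itmHofer}, the result holds with $C=2C_1+2C_2C_3$.
\end{proof}

\section{Proof of the main results}
\label{secMain}

Let $Y$ be admissible. Say that $Y$ has \emph{property \textup{(P)}} if there is a ring isomorphism
\[
\QH_*(Y)\otimes\CC\cong P[f_1^{-1},\dots,f_k^{-1}]
\]
of $\CC$-algebras, where $P$ is a polynomial ring over $\CC$, each $f_i\in P$ is irreducible, and each $f_i$ corresponds to a scalar multiple of $q^A\calS(\ell)$ for some class $A$ and standard loop $\ell$. We prove (P) for the two kinds of factor in turn.

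\subsection{Toric manifolds}

Let $Y$ be a monotone toric manifold of dimension $2n$, with toric divisors $D_1,\dots,D_N$ and corresponding primitive rays $v_1,\dots,v_N\in\ZZ^n$. Let $L$ be the monotone toric fibre. The group $\rH_2(Y,L;\ZZ)$ has a basis $\beta_1,\dots,\beta_N$ with $\beta_i\cdot D_j=\delta_{ij}$ and $\partial\beta_i=v_i$. Writing $Z_i$ for the monomial of $\beta_i$, its complex group ring is
\[
R=\CC[Z_1^{\pm1},\dots,Z_N^{\pm1}].
\]
This is an algebra over $\CC[\rH_2(Y)]$ via $q^A\mapsto\prod_iZ_i^{A\cdot D_i}$.

By Cho--Oh \cite{ChoOh}, through each point of $L$ there is exactly one holomorphic disc of Maslov index $2$ in each class $\beta_i$, and there are no others. So the superpotential is $W=Z_1+\dots+Z_N$. Its Jacobian ring, formed using logarithmic derivatives in the $n$ directions of $\rH^1(L)$, is
\[
\Jac W=R\Big/\Big(\sum_iv_{i1}Z_i,\ \dots,\ \sum_iv_{in}Z_i\Big).
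\]

The next result is a form of the presentation due to Batyrev and Givental \cite{Bat,Giv}; see also \cite{FOOO,SmithToric}. We include a proof along the lines of \cite[Section 3.4]{Smith}, to show that it holds with these coefficients.

\begin{proposition}
\label{propJac}
The closed--open map is an isomorphism $\QH_*(Y)\otimes\CC\to\Jac W$ of algebras over $\CC[\rH_2(Y)]$, and it sends $D_i$ to $Z_i$.
\end{proposition}

\begin{proof}
Form the Floer cohomology of $L$ over $R$, weighting each disc by the monomial of its class. The first page of the Oh spectral sequence is the Koszul complex of the $n$ elements $\sum_iv_{ij}Z_i$ \cite{BC,Smith}. These are linearly independent linear forms, so they form a regular sequence. Hence the Floer cohomology is generated by the unit and equals $\Jac W$.

The length-zero closed--open map $\CO$ is therefore an algebra homomorphism to $\Jac W$. Since $D_i$ is disjoint from $L$, the element $\CO(D_i)$ counts the index $2$ discs weighted by their intersection numbers with $D_i$. So $\CO(D_i)=Z_i$.

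The fan is complete, so there is a relation $\sum a_iv_i=0$ with all $a_i$ positive integers. This defines a class $A$ with $A\cdot D_i=a_i$. The image of $\CO$ contains each $Z_i$ and also $q^{-A}=\prod Z_i^{-a_i}$. It therefore contains each $Z_i^{-1}$, and $\CO$ is surjective.

The fibre of $\Jac W$ over a generic point of $\Spec\CC[\rH_2(Y)]$ is the Jacobian ring of a Laurent polynomial $\sum b_iz^{v_i}$ with generic coefficients. By Kouchnirenko's theorem \cite{Kou}, its dimension is $n!$ times the volume of the convex hull of the $v_i$. As $Y$ is smooth and Fano, this is the number of maximal cones in the fan, which is the total Betti number of $Y$. So $\CO$ is a surjection between modules of equal rank. Its source is free, so it is injective.
\end{proof}

\begin{proposition}
\label{propToric}
Monotone toric manifolds have property \textup{(P)}.
\end{proposition}

\begin{proof}
Let $P$ be the quotient of $\CC[Z_1,\dots,Z_N]$ by the $n$ linear forms above. This is a polynomial ring in $N-n$ variables, and $\Jac W=P[Z_1^{-1},\dots,Z_N^{-1}]$. Since $\Jac W\ne0$, each $Z_i$ is a non-zero linear form in $P$, and hence is irreducible.

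McDuff--Tolman \cite[Sections 1 and 5.1]{MT} compute the Seidel element of the circle subgroup which attains its maximum along $D_i$. In the Fano case they show that the constant sections in $D_i$ contribute $D_i$, and that the contribution of every other section class vanishes. Thus $D_i$, which corresponds to $Z_i$, is of the form $\pm q^A\calS(\ell)$ for a standard loop $\ell$.
\end{proof}

\subsection{Flag manifolds}

Let $h_1,h_2,\dots$ be the complete symmetric functions, with $h_0=1$ and $h_k=0$ for $k<0$. The Schur function of the rectangle with $b$ rows of length $a$ is
\[
s_{a,b}=\det(h_{a-i+j})_{1\le i,j\le b}.
\]
It is a polynomial in $h_1,\dots,h_{a+b-1}$.

\begin{lemma}
\label{lemSchur}
For $a,b\ge1$ the polynomial $s_{a,b}\in\CC[h_1,h_2,\dots]$ is irreducible.
\end{lemma}

\begin{proof}
The standard involution of the ring of symmetric functions exchanges $s_{a,b}$ and $s_{b,a}$, so we may assume $b\le a$. We induct on $b$, starting from $s_{a,1}=h_a$.

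For $b\ge2$ the variable $h_{a+b-1}$ occurs only in the top right entry of the matrix. So $s_{a,b}$ has degree one in this variable, with leading coefficient $\pm s_{a-1,b-1}$. In any non-trivial factorisation one factor must divide this coefficient, which is irreducible by induction. It therefore suffices to show that $s_{a-1,b-1}$ does not divide $s_{a,b}$.

Set $h_a=1$ and $h_k=0$ for all other $k\ge1$. The matrix defining $s_{a,b}$ becomes the identity, whilst the first column of the matrix defining $s_{a-1,b-1}$ vanishes. This rules out divisibility.
\end{proof}

\begin{proposition}
\label{propFlag}
The flag manifold $\Fl_r$ has property \textup{(P)}.
\end{proposition}

\begin{proof}
Let $q_1,\dots,q_{r-1}$ be the monomials of the Schubert curves, whose classes form a basis for $\rH_2(\Fl_r)$. Put $f_i=s_{i,r-i}$ for $0<i<r$, and $f_0=f_r=1$. Kostant's theorem \cite{Kos}, in the explicit form given by Lam--Shimozono \cite{LS}, provides an isomorphism
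\[
\QH_*(\Fl_r)\otimes\CC\cong\CC[h_1,\dots,h_{r-1}][f_1^{-1},\dots,f_{r-1}^{-1}],\qquad q_i\mapsto\frac{f_{i-1}f_{i+1}}{f_i^2}.
\]
The $f_i$ are irreducible by Lemma \ref{lemSchur}, so they generate the group of units modulo scalars.

Let $\Gamma$ be the quotient of the group of units by the scalars and the $q_i$. By the formula for $q_i$, it is a quotient of the cokernel of the Cartan matrix of type $A_{r-1}$. So $|\Gamma|\le r$.

Seidel elements define a homomorphism $\ZZ/r=\pi_1\PU(r)\to\Gamma$. The non-zero elements of $\pi_1\PU(r)$ are represented by the fundamental coweights. By Chaput--Manivel--Perrin \cite{CMP}, their Seidel elements are Schubert classes of positive codimension, up to monomials in the $q_i$. These are non-trivial in $\Gamma$. So the homomorphism is injective, and hence surjective. In particular each $f_i$ is in its image, as required.
\end{proof}

\subsection{Products}
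\label{sscProducts}

\begin{proof}[Proof of Theorem \ref{thmC}]
By the quantum K\"unneth formula \cite{MS}, $\QH_*(X)$ is the tensor product of the corresponding rings for the factors of $X$. An irreducible polynomial remains irreducible when further variables are adjoined, and Seidel elements are compatible with products. So $X$ has property (P), by Propositions \ref{propToric} and \ref{propFlag}.

By unique factorisation, every unit in $P[f_1^{-1},\dots,f_k^{-1}]$ is a scalar multiple of a Laurent monomial in the $f_i$. A unit $u\in\QH_*(X)$ therefore satisfies $u=\lambda q^A\calS(\ell)$ in $\QH_*(X)\otimes\CC$, for some $\lambda\in\CC^\times$ and some standard loop $\ell$.

Now $\QH_*(X)$ is a free abelian group with a basis containing $1$. It contains both $\lambda\cdot1=q^{-A}\calS(\ell)^{-1}u$ and the inverse of this element. Hence $\lambda=\pm1$.
\end{proof}

\subsection{The spectral norm}
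\label{sscNorm}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $C$ and $\delta_0$ from Proposition \ref{propEstimate}. Given $\tphi$, we obtain a homogeneous unit $u\in\QH_*(X\times X)$ with $\gamma_u(\tphi\times\tphi^{-1})\le C\delta$.

The manifold $X\times X$ is admissible, and its standard loops are products of standard loops on $X$. So Theorem \ref{thmC} gives
\[
u=\pm q^A\,\calS(\ell)\otimes\calS(\ell')
\]
for standard loops $\ell$ and $\ell'$. By parts \ref{itmSeidel}, \ref{itmPos} and \ref{itmKunneth} of Lemma \ref{lemProps}, in that order,
\[
\gamma_1(\ell\tphi)=\gamma_{\calS(\ell)}(\tphi)\le\gamma_{\calS(\ell)}(\tphi)+\gamma_{\calS(\ell')}(\tphi^{-1})=\gamma_u(\tphi\times\tphi^{-1})\le C\delta .
\]
Since $\ell\tphi$ is a lift of $\phi$, we conclude that $\gamma(\phi)\le C\delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
We have $d(\phi\psi^{-1},\id)=d(\phi,\psi)$. Whenever this is at most $\delta_0$, Theorem \ref{thmA} gives
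\[
|\gamma(\phi)-\gamma(\psi)|\le\gamma(\phi\psi^{-1})\le C\,d(\phi,\psi).
\]
So $\gamma$ is uniformly continuous, and extends continuously to $\overline{\Ham}(X)$. Symmetry, conjugation invariance and the triangle inequality pass to the limit.

Finally, suppose $\phi\in\overline{\Ham}(X)$ is not the identity. Then it displaces a closed symplectic ball, as do all sufficiently close Hamiltonian diffeomorphisms. By the energy--capacity inequality \cite{Ush}, their spectral norms are at least the capacity of this ball. Hence $\gamma(\phi)>0$.
\end{proof}

\section{Worked examples}
\label{secExamples}

\subsection{A product of projective spaces}
\label{sscEx1}

Let $X=\CP^4\times\CP^4$, with hyperplane classes $H_1$ and $H_2$. Over the group ring we have
\[
\QH_*(X)=\ZZ[H_1^{\pm1},H_2^{\pm1}],\qquad q_i=H_i^5 .
\]
The units are $\pm H_1^aH_2^b$. Modulo signs and monomials $q^A$ they form the group $(\ZZ/5)^2$, so the correcting loop in Theorem \ref{thmA} can be chosen from a list of twenty-five.

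Now specialise to the usual monotone coefficients by setting $q_1=q_2=t^5$. The element $x=H_1H_2^{-1}$ has the same degree as $1$ and satisfies $x^5=1$. One checks that
\[
(x+x^4-1)(x^2+x^3-1)=1 .
\]
So $x+x^4-1$ is a homogeneous unit, defined over $\ZZ$, which is not $\pm$ a monomial. By Theorem \ref{thmC} it is not the Seidel element of any Hamiltonian loop. An argument using only these coefficients would have to exclude it in some other way. Over the group ring it never arises, because it does not lift to a unit.

\subsection{The Grassmannian $\Gr(2,5)$}
\label{sscEx2}

Proposition \ref{propEstimate} applies to $X=\Gr(2,5)$, but the analogue of Theorem \ref{thmC} for loops in $\PU(5)$ fails. Here $\rH_2(X)$ has rank one, so the group ring gives nothing beyond the usual coefficients. The quantum Pieri rule gives $\sigma_{3,2}^2=q\sigma_{3,2}+q^2$, so $\tau=q^{-1}\sigma_{3,2}$ satisfies $\tau(\tau-1)=1$. Thus $\tau$ is a unit of infinite order modulo $\pm q^{\ZZ}$, whereas $\pi_1\PU(5)$ is finite. Our method does not decide whether such a unit can arise from arbitrarily $C^0$-small maps.

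\end{document}
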